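\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hm}{hm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Reff}{R_{\mathrm{eff}}}

\begin{document}

\title[]{Kesten's Bound for Diffusion Limited Aggregation on Random Planar Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kesten showed that $n$ particles of Diffusion Limited Aggregation (DLA) on $\mathbb{Z}^2$ stay within distance $O(n^{2/3})$ of the origin. We prove a bound with the same exponent on random planar maps. Let $T_n$ be the DLA tree with $n$ edges on the uniform infinite planar triangulation, on the spanning-tree-weighted map or on any mated-CRT map. Then, almost surely, for all large $n$,
$$ \diam(T_n) \leq n^{2/3} (\log n)^{C},$$
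even when distances are measured inside the tree. The proof uses no embedding and no invariance principle. It rests on an averaged Beurling estimate and on a uniform bound for the potential kernel of unimodular graphs.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Aggregation in a random geometry}
This paper is concerned with the length of the arms of Diffusion Limited Aggregation (DLA) on a random planar map. In this model, due to Witten \& Sander \cite{WS}, random walkers arrive from infinity one at a time and stick where they first meet the cluster. Kesten \cite{K1, K2} proved that a cluster of $n$ particles in $\mathbb{Z}^2$ has radius $O(n^{2/3})$, and this is still the best known upper bound (see Dembo \& Junge \cite{DJ} for a recent account). Benjamini \& Yadin \cite{BY} extended his method to many transient graphs, and Losev \& Smirnov \cite{LS} gave a different proof based on capacity.

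Interest in DLA on random planar maps comes in part from Quantum Loewner Evolution, proposed by Miller \& Sheffield \cite{MS} as a scaling limit. The size of the cluster can be measured with the metric of the map (the \textit{external} diameter) or with the metric of the cluster itself (the \textit{internal} diameter, which is at least as large). On the spanning-tree-weighted map, Gwynne \& Pfeffer \cite{GP} used an exact relation with loop-erased random walk to show that the external diameter is $n^{2/d + o(1)}$, where $d$ is the volume growth exponent and $0.55 < 2/d < 0.57$. The problem of bounding the internal diameter is raised in \cite[\S 8]{GP}.

The best results on this problem are due to Mithal \cite{Mi}. He proved the bound $o(n)$ on planar maps that satisfy an almost sure quenched invariance principle, and the bound $O(n^{1-\zeta})$, for some $\zeta = \zeta(\gamma)>0$, on the $\gamma$-mated-CRT map. He also showed by example that an invariance principle in probability, which is what is available for the spanning-tree-weighted map, is not enough. We are not aware of any earlier sublinear bound for the internal diameter on that map, or for either diameter on the uniform infinite planar triangulation (UIPT).

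\subsection{The growth bound}
All graphs are infinite, connected and locally finite. Multiple edges and loops are allowed, and a loop contributes 2 to the degree. We write $B_r(v)$ for the set of vertices within distance $r$ of $v$. Simple random walk is denoted by $(X_m)_{m \geq 0}$, its law when started at $z$ by $P_z$, and its hitting time of a set $A$ by $\tau_A = \min\{m \geq 0: X_m \in A\}$.

\begin{quote}
\textbf{Definition.} A graph has property (H) if it is recurrent and the limit $\hm_A(y) = \lim_{z \to \infty} P_z(X_{\tau_A} = y)$ exists for every finite set of vertices $A$ and every $y \in A$.
\end{quote}

This is what is needed to start a walk at infinity. Fix a root $o$ and let $T_0 = \{o\}$. Given $T_{n-1}$, run a walk from infinity until it reaches a vertex of $T_{n-1}$, and obtain $T_n$ by adding the last edge of the walk together with its other endpoint. This is the version of DLA used in \cite{GP, Mi}. The cluster $T_n$ is a tree with $n$ edges, and $\diam(T_n)$ will always mean its internal diameter.

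\begin{theorem}[Growth bound]
Let $G$ be the UIPT (of type II), the infinite spanning-tree-weighted planar map, or the $\gamma$-mated-CRT map for some $0 < \gamma < 2$. There is a constant $C$, depending only on the model, such that almost surely, for all sufficiently large $n$,
$$ \diam(T_n) \leq n^{2/3} (\log n)^C.$$
\end{theorem}

The same bound follows for the external diameter, and the exponent does not depend on $\gamma$. We do not claim that $2/3$ is the true exponent. On the spanning-tree-weighted map, Theorem 1 and \cite{GP} confine the internal exponent, if it exists, to the interval $[2/d, 2/3]$. Theorem 1 follows from two results that have nothing to do with planarity.

\subsection{An averaged Beurling estimate}
Kesten's method, which is also the method of \cite{Mi}, starts from a Beurling estimate: no point of a large connected set carries much harmonic measure. On a random map this requires control of the walk near every vertex, including very atypical ones. We avoid the issue by showing that DLA can only rarely \textit{choose} an edge of large harmonic measure.

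Let $p_k$ be the conditional probability, given the first $k-1$ steps, of the edge that is actually added in step $k$. Let $h_n$ be the height of $T_n$ as a tree rooted at $o$, so that $\diam(T_n) \leq 2 h_n$. The \textit{potential kernel} with pole $v$ is defined by $a_v(v) = 0$ and
$$ a_v(x) = \hm_{\{v,x\}}(x) \cdot \Reff(v,x) \qquad \mbox{for}~x \neq v,$$
where $\Reff$ is the effective resistance. We set
$$ M(r) = \max\Big\{1, \max_{x \in B_r(o)} a_o(x)\Big\} \qquad \mbox{and} \qquad D(r) = \max_{x \in B_r(o)} \deg(x).$$

\begin{theorem}[Averaged Beurling estimate]
Let $G$ have property (H). Then
\begin{equation} \label{eq:beurling}
\sum_{k=1}^{n} p_k^2 \leq M(h_n) \qquad \mbox{for all}~n \geq 1.
\end{equation}
Moreover, for every $t > 0$, with probability at least $1 - 2e^{-t}$,
\begin{equation} \label{eq:height}
h_n \leq 13 \left( n^2 \cdot D(h_n)^2 \cdot M(h_n) \right)^{1/3} + 2t \qquad \mbox{for all}~n \geq 1.
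\end{equation}
\end{theorem}

Inequality \eqref{eq:beurling} reflects a known principle: a new particle increases the logarithm of the capacity by about the square of its harmonic measure. This goes back at least to Halsey \cite{H} and is the basis of \cite{LS}. The point here is that it can replace the pointwise Beurling estimate altogether. Informally, at most $M/\varepsilon^2$ steps have $p_k > \varepsilon$, the remaining steps lengthen a branch at rate about $\varepsilon$, and the two contributions balance near $\varepsilon = n^{-1/3}$.

\subsection{The potential kernel}
To use Theorem 2 we have to bound $a_o$ at \textit{every} vertex of a ball, since DLA may seek out the worst ones. The available estimates for random planar maps, due to Gwynne \& Miller \cite{GM}, concern the root. Their error probabilities decay only like a power of $\log r$, which rules out a union bound. The next result closes this gap.

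A random rooted graph $(G,o)$ is \textit{unimodular} \cite{AL} if it satisfies the mass transport principle
$$ \EE \sum_{v} F(G,o,v) = \EE \sum_{v} F(G,v,o)$$
for every measurable isomorphism-invariant $F \geq 0$. We denote the expected number of visits to the starting point by
$$ \Gamma_v(N) = \sum_{m=0}^{N} P_v(X_m = v).$$
Implicit constants in almost sure statements are allowed to be random.

\begin{theorem}[Uniform bound on balls]
Let $(G,o)$ be unimodular with $\EE \deg(o) < \infty$, and suppose that $G$ has property (H) almost surely. Let $\kappa \in \mathbb{N}$ and let $\phi:[1,\infty) \to [1,\infty)$ be nondecreasing with $\phi(N) = O(N^{1/4})$. If, almost surely,
$$ |B_r(o)| = O(r^{\kappa}) \qquad \mbox{and} \qquad \Gamma_o(N) = O(\phi(N)),$$
then, almost surely,
$$ M(r) = O\left( (\log r)^2 \cdot \phi(r^{2\kappa + 7}) \right).$$
\end{theorem}

The idea is to look at $B_r(o)$ from a distant vertex $z$ chosen by random walk. The kernel $a_z$ is steep on few edges, and these are unlikely to be close to $o$. One well-chosen $z$ then controls the entire ball.

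\subsection{Other graphs}
Theorems 2 and 3 apply well beyond planar maps. Recall that a graph has spectral dimension 2 if $P_o(X_{2m} = o) = m^{-1 + o(1)}$.

\begin{corollary}
The following bounds hold almost surely.
\begin{enumerate}
\item Let $(G,o)$ be unimodular and let all moments of $\deg(o)$ be finite. Suppose that $G$ is almost surely recurrent, one-ended and of spectral dimension 2, with $|B_r(o)| = O(r^{\kappa})$ for some fixed $\kappa$. Then $\diam(T_n) \leq n^{2/3 + o(1)}$.
\item Let $G$ have bounded degrees and property (H), and put $R(r) = \max_{x \in B_r(o)} \Reff(o,x)$. If $R(r) = o(r)$, then $\diam(T_n) = o(n)$. If $R(r) = O(r^{\beta})$ with $0 < \beta < 1$, then $\diam(T_n) = O(n^{2/(3-\beta)})$.
\end{enumerate}
\end{corollary}

The half-line shows that $R(r) = O(r)$ does not suffice for sublinear growth. On $\mathbb{Z}^2$ we have $M(r) = O(\log r)$, so Theorem 2 bounds the internal diameter by $O(n^{2/3} (\log n)^{1/3})$. A direct use of the pointwise Beurling estimate gives only $O(n^{3/4})$ for this quantity, because the radius might be as small as $\sqrt{n}$.

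\subsection{Problems}
Several questions remain open.
\begin{enumerate}
\item Does $\log \diam(T_n)/\log n$ converge on the maps of Theorem 1? Is the limit strictly smaller than $2/3$?
\item Do the internal and the external diameter have different exponents?
\item Does the UIPT satisfy a pointwise Beurling estimate with a polynomial rate, as the mated-CRT maps do \cite{Mi}?
\item Can the factor $(\log r)^2$ be removed from Theorem 3?
\end{enumerate}

\section{Proof of Theorem 1}
We collect the known facts about the three models in \S 2.1 and bound the degrees in \S 2.2. In \S 2.3 we deduce Theorem 1 from Theorems 2 and 3.

\subsection{Known facts}
Each of the maps in Theorem 1 has the following properties.
\begin{enumerate}
\item[(a)] It is almost surely recurrent and one-ended, and $\deg(o)$ has an exponential tail. The rooted graph $(G,o)$ is unimodular; for the first two models this holds after biasing the law by $1/\deg(o)$. See \cite{AS, GN} for the UIPT, \cite{Ch} for the spanning-tree-weighted map and \cite{BE, GMS} for the mated-CRT maps.
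\item[(b)] There is a constant $d < \infty$ such that $|B_r(o)| = r^{d + o(1)}$ almost surely \cite{DG}.
\item[(c)] There are constants $\alpha, p > 0$ such that \cite{GM}
$$ \PP\big( \Reff(o, \partial B_r(o)) > (\log r)^p \big) = O\left((\log r)^{-\alpha}\right).$$
\end{enumerate}
The biasing in (a) changes neither the null sets nor the form of the tail bounds, so we may assume that $(G,o)$ is unimodular.

The uniform spanning tree of a recurrent, one-ended, unimodular graph is almost surely one-ended \cite{EH}, and a recurrent graph with this property has property (H) by \cite[Theorem 14.2]{BLPS}. Thus (a) implies (H).

Apply (c) and the Borel--Cantelli lemma along $r_k = \lceil \exp(k^{2/\alpha}) \rceil$. The resistance is nondecreasing in $r$ and $\log r_{k+1}/\log r_k \to 1$, so it is almost surely $O((\log r)^p)$. A walk of $N$ steps does not reach $\partial B_{N+1}(o)$. Hence, almost surely,
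\begin{equation} \label{eq:returns}
\Gamma_o(N) \leq \deg(o) \cdot \Reff(o, \partial B_{N+1}(o)) = O\left((\log N)^p\right).
\end{equation}

\subsection{Degrees in a ball}
Let $V_K$ be the set of vertices $v$ with $|B_r(v)| \leq K r^{\kappa}$ for all integers $r \geq 1$. If $v \in V_K \cap B_r(u)$, then $B_r(u) \subset B_{2r}(v)$. Therefore
\begin{equation} \label{eq:packing}
|V_K \cap B_r(u)| \leq K (2r)^{\kappa} \qquad \mbox{for every vertex}~u.
\end{equation}

\begin{lemma} \label{lem:degree}
Let $(G,o)$ be unimodular with $|B_r(o)| = O(r^{\kappa})$ almost surely. If $\sum_{j} 2^{j \kappa}\, \PP(\deg(o) > t_j) < \infty$, then almost surely $D(2^j) \leq t_j$ for all large $j$.
\end{lemma}
\begin{proof}
Let every vertex of $V_K$ send unit mass to every vertex of degree larger than $t_j$ within distance $2^j$. The mass transport principle and \eqref{eq:packing} give
$$ \PP\left(o \in V_K,~ D(2^j) > t_j\right) \leq K \cdot 2^{(j+1)\kappa} \cdot \PP(\deg(o) > t_j).$$
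This is summable in $j$, and almost surely $o \in V_K$ for some $K \in \mathbb{N}$.
\end{proof}

\subsection{Proof of Theorem 1}
\begin{proof}
Fix an integer $\kappa > d$. Lemma \ref{lem:degree}, with $t_j$ a large multiple of $j$, shows that $D(r) = O(\log r)$. By (b) and \eqref{eq:returns}, Theorem 3 applies with $\phi(N) = (1 + \log N)^p$ and shows that $M(r) = O((\log r)^{p+2})$. Now condition on $G$. By Theorem 2, there is almost surely a finite $t$ for which \eqref{eq:height} holds. Since $h_n \leq n$,
$$ \diam(T_n) \leq 26 \left(n^2 D(n)^2 M(n)\right)^{1/3} + 4t = O\left( n^{2/3} (\log n)^{(p+4)/3} \right).$$
Any $C > (p+4)/3$ has the required property.
\end{proof}

\section{Proof of Theorem 2}
Here $G$ is a fixed graph with property (H). \S 3.1 recalls some potential theory, \S 3.2 computes the effect of adding one vertex, and \S 3.3 gives a form of Kesten's method that allows exceptional steps. These are combined in \S 3.4.

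\subsection{Green functions}
We write $\Delta f(x) = \sum (f(y) - f(x))$, where the sum runs over all edges from $x$ to a neighbor $y$. For a nonempty set $A$, let
$$ g_A(x,z) = \frac{1}{\deg(z)} \sum_{m \geq 0} P_x(X_m = z,~ m < \tau_A).$$
This function is symmetric and vanishes if either variable is in $A$. Outside $A$ it satisfies $\Delta g_A(\cdot,z) = -1_{\{z\}}$. We abbreviate $g_{\{v\}}$ to $g_v$ and recall that $g_v(x,x) = \Reff(v,x)$. For $x \notin A$, the strong Markov property gives
\begin{equation} \label{eq:green}
g_A(z,x) = P_z(X_{\tau_{A \cup \{x\}}} = x) \cdot g_A(x,x) \leq g_A(x,x).
\end{equation}
If $A$ is finite, property (H) therefore shows that $u_A(x) = \lim_{z \to \infty} g_A(x,z)$ exists. It vanishes on $A$, and
\begin{equation} \label{eq:u}
u_A(x) = \hm_{A \cup \{x\}}(x) \cdot g_A(x,x) \qquad \mbox{for}~x \notin A.
\end{equation}
In particular, $u_{\{v\}} = a_v$.

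Let $e$ be an edge joining $x \notin A$ to $A$. Summing over the time of the last step, we see that a walk started at $z \notin A$ enters $A$ through $e$ with probability $g_A(z,x)$. This has three consequences.
\begin{enumerate}
\item[(i)] A walk from infinity enters $A$ through $e$ with probability $u_A(x)$.
\item[(ii)] If $x$ is adjacent to $A$, then $g_A(x,x) \leq 1$.
\item[(iii)] For $z \neq v$ we have $\Delta g_v(\cdot, z) = 1_{\{v\}} - 1_{\{z\}}$, because the entrance probabilities sum to 1 by recurrence. Letting $z \to \infty$ gives $\Delta a_v = 1_{\{v\}}$.
\end{enumerate}

\subsection{Adding one vertex}
For a finite set $A$ containing $o$, define
$$ \rho(A) = \sum_{y \in A} \hm_A(y) \cdot a_o(y).$$
This plays the role of the logarithm of the capacity of a planar set.

\begin{lemma} \label{lem:increment}
If $x \notin A$ is adjacent to $A$, then $\rho(A \cup \{x\}) - \rho(A) \geq u_A(x)^2$.
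\end{lemma}
\begin{proof}
Put $f_A(v) = E_v\, a_o(X_{\tau_A})$, so that $f_A(v) \to \rho(A)$ as $v \to \infty$. The strong Markov property at time $\tau_A$ gives
$$ g_o(v,z) = g_A(v,z) + E_v\, g_o(X_{\tau_A}, z).$$
The expectation is a finite sum, and letting $z \to \infty$ yields $a_o = u_A + f_A$. Let $A' = A \cup \{x\}$. Since $\tau_{A'} \leq \tau_A$, we also have $f_A(v) = E_v\, f_A(X_{\tau_{A'}})$. Hence
$$ f_{A'}(v) - f_A(v) = E_v\, u_A(X_{\tau_{A'}}) = u_A(x) \cdot P_v(X_{\tau_{A'}} = x).$$
Letting $v \to \infty$, we obtain $\rho(A') - \rho(A) = u_A(x) \hm_{A'}(x)$. Finally, $\hm_{A'}(x) \geq u_A(x)$ by \eqref{eq:u} and (ii).
\end{proof}

\subsection{Kesten's method with exceptions}
The usual argument \cite{BY, K1} takes a union bound over paths. It is more convenient here to weight vertices exponentially by their depth, a standard device for bounding the height of a random tree. For $\varepsilon > 0$, let $F_n(\varepsilon)$ be the number of $k \leq n$ with $p_k > \varepsilon$.

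\begin{lemma} \label{lem:kesten}
Let $\varepsilon, s > 0$. With probability at least $1 - e^{-s}$, for all $n \geq 1$,
$$ h_n \log 2 \leq F_n(\varepsilon) \log 3 + 2 \varepsilon n D(h_n) + s.$$
\end{lemma}
\begin{proof}
Write $|v|$ for the distance from $o$ to $v$ in the tree, and let $Z_n = \sum_{v \in T_n} 2^{|v|}$. Condition on the first $n$ steps. For an edge $e$ with exactly one endpoint $y_e$ in $T_n$, let $q_e$ be the probability that $e$ is added next. If it is added, then
$$ Z_{n+1} = Z_n + 2 \cdot 2^{|y_e|} \leq 3 Z_n.$$
Since $T_n \subset B_{h_n}(o)$, each vertex is equal to $y_e$ for at most $D(h_n)$ edges. The conditional expectation of $Z_{n+1} 3^{-(F_{n+1}(\varepsilon) - F_n(\varepsilon))}$ is therefore at most
$$ \sum_{q_e > \varepsilon} q_e Z_n + \sum_{q_e \leq \varepsilon} q_e \left( Z_n + 2 \cdot 2^{|y_e|} \right) \leq \left(1 + 2 \varepsilon D(h_n)\right) Z_n.$$
It follows that
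$$ W_n = Z_n \cdot 3^{-F_n(\varepsilon)} \cdot \exp\Big( - 2 \varepsilon \sum_{k=0}^{n-1} D(h_k) \Big)$$
is a nonnegative supermartingale with $W_0 = 1$. By the maximal inequality, $\sup_n W_n \leq e^{s}$ with probability at least $1 - e^{-s}$. It remains to use $2^{h_n} \leq Z_n$ and $D(h_k) \leq D(h_n)$, and to take logarithms.
\end{proof}

\subsection{Proof of Theorem 2}
\begin{proof}
Let $A_k$ be the vertex set of $T_k$. By (i) and Lemma \ref{lem:increment}, we have $p_k^2 \leq \rho(A_k) - \rho(A_{k-1})$. Since $\rho(A_0) = 0$ and $\rho(A_n) \leq M(h_n)$, summation gives \eqref{eq:beurling}. In particular,
$$ F_n(\varepsilon) \leq M(h_n)/\varepsilon^2.$$
Apply Lemma \ref{lem:kesten} with $\varepsilon = 2^{-j}$ and $s = t + j$ for every integer $j \geq 0$. All the resulting inequalities hold with probability at least $1 - \sum_{j \geq 0} e^{-t-j} \geq 1 - 2e^{-t}$. On this event, fix $n \geq 1$ and write
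$$ M = M(h_n), \qquad D = D(h_n), \qquad L = (n^2 D^2 M)^{1/3}.$$
If $M \geq nD$, then $L \geq n \geq h_n$ and there is nothing to prove. Otherwise $\varepsilon_0 = (M/(nD))^{1/3} < 1$, and we choose $j$ so that $\varepsilon = 2^{-j}$ lies in $(\varepsilon_0/2, \varepsilon_0]$. Then
$$ F_n(\varepsilon) \leq \frac{4M}{\varepsilon_0^2} = 4L, \qquad \varepsilon n D \leq L, \qquad j \leq 2^j \leq 2 (nD)^{1/3} \leq 2L.$$
Thus $h_n \log 2 \leq (4 \log 3 + 4) L + t$, which implies $h_n \leq 13 L + 2t$.
\end{proof}

\section{Proof of Theorem 3}
\S 4.1 records three properties of the potential kernel. \S 4.2 shows that a random walk spends little time near places where the kernel is large. In \S 4.3 we reverse the walk and bring this information back to the root.

\subsection{Three properties of the kernel}
These facts belong to the standard theory of recurrent potential kernels (see \cite{BE}); we include the short proofs.

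\begin{lemma} \label{lem:kernel}
Let $G$ have property (H), and let $v,x,z$ be vertices.
\begin{enumerate}
\item We have $a_v(x) \leq a_v(z) + a_z(x)$.
\item For every $m \geq 0$, we have $E_v\, a_v(X_m) \leq \Gamma_v(m)$.
\item For every $s > 0$, the function $f = \min(a_v, s)$ satisfies
$$ \sum_{\mathrm{edges}~\{y,y'\}} (f(y) - f(y'))^2 \leq s.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $z \neq v$. For $w \notin \{v,z\}$, the function
$$ g_v(\cdot, w) - g_v(\cdot, z) - g_z(\cdot, w)$$
is bounded by \eqref{eq:green} and harmonic by (iii). By recurrence it is constant, and evaluating at $v$ shows that the constant is $-g_z(v,w)$. Letting $w \to \infty$ gives
$$ a_v(x) - a_z(x) = g_v(x,z) - a_z(v).$$
By \eqref{eq:green}, the right side is largest at $x = z$, where the left side equals $a_v(z)$.

(2) Since $\Delta a_v = 1_{\{v\}}$, we have $E_v\, a_v(X_m) = \sum_{k < m} P_v(X_k = v)/\deg(v)$.

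(3) Fix $w \neq v$ and an integer $\ell$ with $w \in B_{\ell}(v)$. Let $g = g_A(\cdot, w)$, where $A = \{v\} \cup B_{\ell}(v)^c$, and let $\psi = \min(g,s)$. Both functions have finite support and vanish on $A$. Along each edge, the increment of $\psi$ lies between 0 and the increment of $g$. Summation by parts therefore gives
\begin{align*}
\sum_{\{y,y'\}} (\psi(y) - \psi(y'))^2 &\leq \sum_{\{y,y'\}} (\psi(y) - \psi(y'))(g(y) - g(y')) \\
&= -\sum_{y} \psi(y) \Delta g(y) = \psi(w) \leq s.
\end{align*}
Now let $\ell \to \infty$ and then $w \to \infty$, using Fatou's lemma each time.
\end{proof}

\subsection{Bad pairs are rare}
Fix $K \in \mathbb{N}$ and, with $V_K$ as in \S 2.2, let
$$ S = \left\{ v \in V_K: \Gamma_v(N) \leq K \phi(N) ~\mbox{for all integers}~N \geq 1 \right\}.$$
For $j \geq 1$ we put
$$ r_j = 2^j, \qquad N_j = r_j^{2\kappa + 6}, \qquad \lambda_j = j^2 \phi(N_j).$$
An ordered pair of vertices $(u,v)$ is called \textit{$j$-bad} if
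$$ u, v \in S \qquad \mbox{and} \qquad \max_{x \in B_{r_j}(v)} a_u(x) > \lambda_j + 1.$$

\begin{lemma} \label{lem:bad}
There is a summable sequence $(\delta_j)$, depending only on $K$, $\kappa$ and $\phi$, such that for every graph with property (H) and every vertex $u$,
$$ \frac{1}{N_j} \sum_{m=1}^{N_j} P_u\big( (u, X_m) ~\mbox{is $j$-bad} \big) \leq \delta_j.$$
\end{lemma}
\begin{proof}
We may assume $u \in S$, and we drop the index from $r_j$, $N_j$ and $\lambda_j$. By Lemma \ref{lem:kernel}(2) and Markov's inequality,
\begin{equation} \label{eq:markov}
P_u(a_u(X_m) > \lambda) \leq \frac{K \phi(N)}{\lambda} = \frac{K}{j^2} \qquad \mbox{for}~m \leq N.
\end{equation}
It remains to bound the time spent in the set
$$ U = \{v: (u,v) ~\mbox{is $j$-bad and}~ a_u(v) \leq \lambda\}.$$
Let $f = \min(a_u, \lambda + 1)$, and call an edge \textit{steep} if $f$ changes by at least $1/r$ along it. By Lemma \ref{lem:kernel}(3), there are at most $r^2(\lambda + 1)$ steep edges in the whole graph. If $v \in U$, then $f$ increases by at least 1 along some path of length at most $r$ starting at $v$. So $v$ is within distance $r$ of both endpoints of a steep edge. Since $U \subset V_K$, inequality \eqref{eq:packing} gives
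$$ |U| \leq r^2 (\lambda + 1) \cdot K (2r)^{\kappa}.$$
By the strong Markov property, the expected number of visits to a given $v \in U$ up to time $N$ is at most $\Gamma_v(N) \leq K \phi(N)$. Together with \eqref{eq:markov}, this proves the inequality with
$$ \delta_j = \frac{K}{j^2} + \frac{K^2 2^{\kappa} r^{\kappa + 2} (\lambda + 1) \phi(N)}{N}.$$
We have $(\lambda + 1) \phi(N) = O(j^2 N^{1/2})$ and $N^{1/2} = r^{\kappa + 3}$. The second term is thus $O(j^2 2^{-j})$, and $(\delta_j)$ is summable.
\end{proof}

\subsection{Proof of Theorem 3}
\begin{proof}
Let $\PP^*$ be the law obtained by biasing $(G,o)$ by $\deg(o)$ and then running a random walk from $o$. Events concerning $(G,o)$ are null under $\PP^*$ exactly when they are null under $\PP$. The quantity $\deg(u) P_u(X_m = v)$ is symmetric in $u$ and $v$. The mass transport principle therefore shows that, under $\PP^*$,
\begin{equation} \label{eq:reverse}
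(G, o, X_m) \quad \mbox{has the same law as} \quad (G, X_m, o).
\end{equation}
In particular, the Markov chain $(G, X_m)_{m \geq 0}$ of rooted graphs is stationary.

Let $Y_j$ be the proportion of times $1 \leq m \leq N_j$ at which at least one of the pairs $(o, X_m)$ and $(X_m, o)$ is $j$-bad. Lemma \ref{lem:bad} and \eqref{eq:reverse} give $\EE^* Y_j \leq 2 \delta_j$. Hence $\sum_j Y_j < \infty$ and $Y_j \to 0$ almost surely.

By Birkhoff's ergodic theorem, the proportion of times $1 \leq m \leq N_j$ with $X_m \in S$ converges almost surely to $\PP^*(o \in S \mid \mathcal{I})$, where $\mathcal{I}$ is the invariant $\sigma$-field. This limit is almost surely positive on the event $\{o \in S\}$.

Almost surely on this event, for every large $j$, we can therefore find a vertex $z \in S$ such that neither $(o,z)$ nor $(z,o)$ is $j$-bad. As both vertices are in $S$, this means that
$$ a_o(z) \leq \lambda_j + 1 \qquad \mbox{and} \qquad \max_{x \in B_{r_j}(o)} a_z(x) \leq \lambda_j + 1.$$
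Lemma \ref{lem:kernel}(1) now gives $M(r_j) \leq 2 \lambda_j + 2$. For a general large $r$, choose $j$ with $r \leq r_j < 2r$. Then $N_j \leq r^{2\kappa + 7}$, and so
$$ M(r) \leq 4 j^2 \phi(N_j) = O\left( (\log r)^2 \cdot \phi(r^{2\kappa + 7}) \right).$$
By assumption, almost surely $o \in S$ for some $K \in \mathbb{N}$. This completes the proof.
\end{proof}

\section{Proof of the Corollary}
\begin{proof}
(1) We may take $\kappa$ to be an integer. Property (H) holds as explained in \S 2.1. By the spectral theorem, $P_o(X_{2m+1} = o) \leq P_o(X_{2m} = o)$, so $\Gamma_o(N) = O(N^{\delta})$ almost surely for every $\delta > 0$. Theorem 3, with $\phi(N) = N^{\delta}$ and $\delta$ arbitrarily small, gives $M(r) = r^{o(1)}$. Lemma \ref{lem:degree}, with $t_j = 2^{\delta j}$, gives $D(r) = r^{o(1)}$. The claim follows from \eqref{eq:height} and $h_n \leq n$.

(2) By the definition of the potential kernel, $M(r) \leq \max\{1, R(r)\}$. Since the degrees are bounded, \eqref{eq:height} shows that almost surely
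$$ h_n^3 = O\left(n^2 M(h_n)\right).$$
If $R(r) = o(r)$, then $M(h_n) \leq M(n) = o(n)$, and thus $h_n = o(n)$. If $R(r) = O(r^{\beta})$, then $h_n^{3 - \beta} = O(n^2)$.
\end{proof}

\end{document}
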